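% Claude. Autonomous unpublished manuscript
\input amstex
\documentstyle{amsppt}
\magnification=\magstep1 \NoRunningHeads

\topmatter

\title A short proof of realizability of spectral multiplicities
\endtitle

\abstract A short Baire category proof is given of Danilenko's theorem that every set of positive integers containing 2 is the set of spectral multiplicities of a weakly mixing transformation. The proof works with any positive integer in place of 2, so every non-empty set of positive integers is realizable.
\endabstract

\endtopmatter
\document

\head 0. Introduction
\endhead

By a transformation we mean an invertible measure preserving map $T$ of a standard non-atomic probability space $(X,\mu)$. Its {\it Koopman operator} $U_Tf:=f\circ T$ acts in $L^2(X,\mu)$ and preserves the orthocomplement $L^2_0(X,\mu)$ to the constants. The essential values of the spectral multiplicity function of $U_T\restriction L^2_0(X,\mu)$ form a subset $\Cal M(T)$ of $\Bbb N\cup\{\infty\}$, where $\Bbb N:=\{1,2,\dots\}$. The spectral multiplicity problem asks:
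\roster
\item"---"
{\it Which sets are realizable, i.e. equal to $\Cal M(T)$ for an ergodic $T$?}
\endroster

Compact group extensions, brought into the subject by Oseledets \cite{Os} and developed in \cite{Ro} and \cite{G--L}, led to the realization of all sets containing 1 \cite{KL} (see also \cite{Ag2}). The set $\{2\}$ was realized on Cartesian squares by Ageev \cite{Ag1} and Ryzhikov \cite{Ry1}. Later Ageev obtained every singleton $\{n\}$ from generic actions of an auxiliary non-Abelian group \cite{Ag3}. His argument was simplified and extended in \cite{Da1}, \cite{Ry2} and \cite{DaS}.

Katok and Lema\'nczyk \cite{KaL} combined group extensions with Cartesian squares to realize finite sets containing 2. Danilenko then proved that $E\cup\{2\}$ has a weakly mixing realization for every $E\subset\Bbb N$ \cite{Da2}. Other versions of that proof, including a mixing one and a generic one, are in \cite{Da3} and \cite{Da4, Section~4}. Only special families of sets avoiding both 1 and 2 are listed as realizable in the survey \cite{Da4}, and we know of no later solution of the general problem.

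Our purpose is to give a simple proof of Danilenko's theorem. It is the case $n=2$, $\infty\notin E$ of the following statement. The extra generality does not lengthen the argument.

\proclaim{Main Theorem} For each $n\in\Bbb N$ and each $E\subset\Bbb N\cup\{\infty\}$, some weakly mixing transformation $S$ satisfies $\Cal M(S)=E\cup\{n\}$.
\endproclaim

As in \cite{G--L}, \cite{KL} and \cite{Da2}, $S$ is a compact Abelian extension of a transformation $T$. Thus $U_S$ splits into $U_T$ and countably many weighted operators, and one counts how many of these are unitarily equivalent. The main work is to make the weighted operators have simple spectrum, and be spectrally disjoint unless a symmetry identifies them, although $\Cal M(T)=\{n\}$. In \cite{Da2} this takes an inductive rank-one construction with a cocycle, a cohomology equation, a computation of weak limits of powers, the Ageev--Ryzhikov theorem on Cartesian squares and a lemma from \cite{KaL} on tensor products.

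None of these is used here. We take for $T$ a central element in a generic action of the auxiliary group from \cite{DaS}, and extend $T$ by the translates of one generic circle-valued function. The three properties that we need are of type $G_\delta$. By Rokhlin's lemma and its version for amenable groups, each of them is generic as soon as it holds in {\it one} example, and the three examples may differ. The new point is the third example. There $T$ is not even ergodic, and the sum of the weighted operators, taken up to symmetry, is just the multiplication by a one-to-one function. Apart from textbook facts, the only result quoted without proof is the conjugacy lemma for amenable groups (Lemma~2.2).

\head 1. Algebraic lemma
\endhead

Let $G$ be the additive group $\Bbb Z[t,t^{-1}]$ of Laurent polynomials and let
$$
P:=\{p\in\Bbb Z[t]\mid p(0)\ne0\}.
$$
Every non-zero element of $G$ can be written uniquely as $t^ip$ with $i\in\Bbb Z$ and $p\in P$. The next statement is a torsion-free variant of the algebraic lemmas of \cite{KL} and \cite{Da2}. The idea of adjoining remote translates comes from \cite{Da2}.

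\proclaim{Algebraic Lemma} For every sequence $e_0,e_1,\dots$ in $\Bbb N\cup\{\infty\}$, there is a subgroup $H\subset G$ such that
$$
\#\{i\in\Bbb Z\mid t^ip\in H\}=e_{\deg p}\quad\text{for all }p\in P.\tag1-1
$$
\endproclaim

\demo{Proof} For $0\ne q\in\Bbb Q[t,t^{-1}]$, let $w(q)$ be the difference between the highest and the lowest exponents in $q$. For a $\Bbb Q$-linear subspace $L\subset\Bbb Q[t,t^{-1}]$, put $m_L(q):=\#\{i\in\Bbb Z\mid t^iq\in L\}$. Neither $w(q)$ nor $m_L(q)$ changes when $q$ is multiplied by a non-zero monomial $ct^i$. Call $L$ {\it admissible} if $\dim L<\infty$ and $m_L(q)\le e_{w(q)}$ for all $q\ne0$.

Suppose that $L$ is admissible, $p\in P$ and $m_L(p)<e_{\deg p}$. We claim that there is an admissible $L'\supset L$ with $m_{L'}(p)>m_L(p)$. Choose $d$ so that all exponents in $p$ and in the elements of $L$ lie in $[-d,d]$. Take $N>3d$ and put $L':=L+\Bbb Qt^Np$. Since $t^Np\notin L$, we have $m_{L'}(p)>m_L(p)$. The elements of $L'\setminus L$ are
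$$
ct^Np+l,\qquad 0\ne c\in\Bbb Q,\ l\in L.
$$
They all have the same highest exponent, so $m_{L'}(q)\le m_L(q)+1$ for every $q\ne 0$. If equality holds then some $t^iq$ is of the above form. When $l=0$, we have $m_L(q)=m_L(p)<e_{w(q)}$. When $l\ne0$, we have $w(q)\ge N-d>2d$ and hence $m_L(q)=0<e_{w(q)}$. Thus $L'$ is admissible, as claimed.

Let $p_1,p_2,\dots$ list each element of $P$ infinitely many times. Start with $L_0:=\{0\}$. If $m_{L_{k-1}}(p_k)<e_{\deg p_k}$, obtain $L_k$ by applying the claim to $L_{k-1}$ and $p_k$. Otherwise put $L_k:=L_{k-1}$. For each $p\in P$, the non-decreasing sequence $m_{L_k}(p)$ tends to $e_{\deg p}$. Hence $H:=G\cap\bigcup_kL_k$ satisfies \thetag{1-1}.
\qed
\enddemo

\head 2. $G_\delta$-properties, dense orbits, independent numbers
\endhead

The four lemmata of this section are well known (for the first one see, e.g., \cite{Na}). Hilbert spaces are separable and their unitary groups carry the strong operator topology. Two unitary operators are {\it spectrally disjoint} if their measures of maximal spectral type are mutually singular.

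\proclaim{Lemma 2.1} Let $m\in\Bbb N$. Each of the following conditions defines a $G_\delta$-set of unitary operators $U$, or of pairs $(U,V)$:
\roster
\item"\rom{(i)}" the spectral multiplicity of $U$ is at most $m$,
\item"\rom{(ii)}" $U$ has continuous spectrum,
\item"\rom{(iii)}" $U$ and $V$ are spectrally disjoint.
\endroster
\endproclaim

\demo{Proof} Fix a dense sequence $(f_k)_{k\ge1}$ in the unit sphere.

(i) Let $O_k$ be the set of $U$ for which there are vectors $g_1,\dots,g_m$ and complex Laurent polynomials $q_{ij}$ such that $\|f_i-\sum_{j=1}^mq_{ij}(U)g_j\|<1/k$ for all $i\le k$. This set is open. If (i) holds then the space is a sum of at most $m$ cyclic subspaces, so $U\in\bigcap_kO_k$. If (i) fails then, on some reducing subspace, $U$ is the multiplication by $z$ in $L^2(\Bbb T,\nu;\Bbb C^{m+1})$ for a probability $\nu$. Suppose that $U\in\bigcap_kO_k$ and project onto this subspace. Then the standard basis of $\Bbb C^{m+1}$, viewed as a tuple of constant functions, is an $L^2$-limit of tuples of functions whose values at a.e. $z$ lie in the span of $m$ vectors. A subsequence converges a.e. This is impossible, because these tuples have determinant 0 and their limit has determinant 1.

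(ii), (iii) Put $\sigma_U:=\sum_k2^{-k}\sigma_{U,f_k}$, where $\sigma_{U,f}$ is the spectral measure of $f$. This is a probability of maximal spectral type for $U$. Its Fourier coefficients are continuous in $U$, so $U\mapsto\sigma_U$ is $*$-weakly continuous. Conditions (ii) and (iii) mean respectively that
$$
(\sigma_U\times\sigma_U)(\{(z,z)\mid z\in\Bbb T\})=0\quad\text{and}\quad
\inf_g\bigg(\int g\,d\sigma_U+\int(1-g)\,d\sigma_V\bigg)=0,
$$
where $g$ runs over the continuous functions $\Bbb T\to[0,1]$. Both left-hand sides are non-negative and upper semicontinuous. Hence their zero sets are $G_\delta$.
\qed
\enddemo

For a countable group $\Gamma$, let $\Cal A_\Gamma$ be the set of its $\mu$-preserving actions on $X$. It is a Polish space in the topology of strong convergence of the Koopman operator of each group element. An action is {\it free} if a.e. point has trivial stabilizer. The following extension of the Halmos conjugacy lemma is a standard consequence of the Rokhlin lemma of Ornstein and Weiss \cite{OW}. See \cite{Ke, Proposition~10.1 and p.~91} or \cite{BK, Sections~2.1 and 3.2}.

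\proclaim{Lemma 2.2} Let $\Gamma$ be a countably infinite amenable group and let $a\in\Cal A_\Gamma$ be free. Then the actions isomorphic to $a$ are dense in $\Cal A_\Gamma$.
\endproclaim

Let $\Cal F$ be the Polish group of measurable functions $X\to\Bbb T$ with the $L^2$-metric.

\proclaim{Lemma 2.3} If $T$ is aperiodic and $\phi\in\Cal F$ then the functions $\phi\cdot(\psi\circ T)/\psi$, $\psi\in\Cal F$, are dense in $\Cal F$.
\endproclaim

\demo{Proof} Take $\phi'\in\Cal F$, $h\in\Bbb N$ and a Rokhlin tower $B,TB,\dots,T^{h-1}B$ of measure greater than $1-1/h$. Put $\psi:=1$ on $B$ and outside the tower. Define $\psi$ on the other levels successively by $\psi(Tx):=\psi(x)\phi'(x)/\phi(x)$. Then $\phi\cdot(\psi\circ T)/\psi=\phi'$ off a set of measure less than $2/h$.
\qed
\enddemo

A family of elements of $\Bbb T$ is {\it independent} if a finite product of integer powers of its members equals 1 only when all the exponents vanish. The next fact goes back to von Neumann \cite{vN}.

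\proclaim{Lemma 2.4} For every standard Borel space $Y$, there is a Borel map $\theta:Y\to\Bbb T$ such that the family $(\theta(y))_{y\in Y}$ is independent.
\endproclaim

\demo{Proof} We may assume that $Y\subset\{0,1\}^{\Bbb N}$. Let $A_y$ consist of the integers with binary expansions $1y_1\dots y_j$, $j\in\Bbb N$. Put $\theta(y):=\exp(2\pi i\sum_{N\in A_y}2^{-N!})$. The sets $A_y$ are infinite and their pairwise intersections are finite. Hence a non-trivial product of powers of the $\theta(y)$ equals $\exp(2\pi is)$, where $s=\sum_Nc_N2^{-N!}$, the integers $c_N$ are bounded and infinitely many of them are non-zero. The number $2^{M!}s$ differs from an integer by $2^{M!}\sum_{N>M}c_N2^{-N!}$. For large $M$, the latter is less than 1 in modulus, and it is not 0 because its first non-zero term outweighs the rest. Thus $s\notin\Bbb Z$.
\qed
\enddemo

\head 3. Proof of Main Theorem
\endhead

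Let $\Lambda:=\Bbb Z^n\rtimes(\Bbb Z/n\Bbb Z)$, where $\Bbb Z/n\Bbb Z$ permutes the coordinates cyclically, and let $\Gamma:=\Bbb Z\times\Lambda$. This group is virtually Abelian and hence amenable. An action $a\in\Cal A_\Gamma$ is a collection of transformations $T$, $R$ and $Q_j$, $j\in\Bbb Z/n\Bbb Z$, such that $T$ commutes with all of them, the $Q_j$ commute with each other,
$$
R^n=\text{Id}\quad\text{and}\quad RQ_jR^{-1}=Q_{j+1}.
$$
We write $Q$ for $Q_0$. Given $(a,\phi)\in\Cal A_\Gamma\times\Cal F$ and $g=\sum_ig_it^i\in G$, define a function $\phi_g\in\Cal F$ and a unitary operator $V_g$ in $L^2(X,\mu)$ by
$$
\phi_g:=\prod_i(\phi\circ Q^i)^{g_i},\qquad V_gf:=\phi_g\cdot(f\circ T).
$$
Then $V_0=U_T$, $\phi_{g+g'}=\phi_g\phi_{g'}$ and $\phi_{tg}=\phi_g\circ Q$. Since $Q$ commutes with $T$,
$$
V_{tg}=U_QV_gU_Q^{-1}.\tag3-1
$$
Finally, put $W:=\bigoplus_{p\in P}V_p$.

\proclaim{Lemma 3.1} The pairs $(a,\phi)$ with the following properties form a dense $G_\delta$ in $\Cal A_\Gamma\times\Cal F$:
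\roster
\item"\rom{(a)}" $T$ and all $Q_jQ_k^{-1}$, $j\ne k$, are weakly mixing,
\item"\rom{(b)}" the spectral multiplicity of $U_T$ is at most $n$,
\item"\rom{(c)}" $W$ has simple continuous spectrum and is spectrally disjoint from $U_T$.
\endroster
\endproclaim

\demo{Proof} The functions $\phi\circ Q^i=U_Q^i\phi$ depend continuously on $(a,\phi)$. Hence so do $\phi_g$, $V_g$ and $W$. By Lemma~2.1, each of the three properties defines a $G_\delta$-set.

Each property is preserved when $(a,\phi)$ is transported by an isomorphism of measure spaces. It is also preserved when $\phi$ is replaced with $\phi\cdot(\psi\circ T)/\psi$. Indeed, $\phi_g$ then becomes $\phi_g\cdot(\psi_g\circ T)/\psi_g$, so $V_g$ is conjugated by the operator of multiplication by $\psi_g$. Suppose that a property holds for one pair $(a,\phi)$ with $a$ free. By Lemma~2.3, the closure of the corresponding $G_\delta$-set contains $\{a'\}\times\Cal F$ for every $a'$ isomorphic to $a$. By Lemma~2.2, this set is dense. In view of the Baire theorem, it remains to find such a pair for each of the three properties {\it separately}, on any standard non-atomic probability space.

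{\it Example for} (a). Take the Bernoulli action of $\Gamma$ on $[0,1]^\Gamma$ and any $\phi$. This action is free, and each element of infinite order acts as a Bernoulli transformation.

{\it Example for} (b). Take independent $\lambda,\lambda_0,\dots,\lambda_{n-1}\in\Bbb T$ and any $\phi$. On the space $\Bbb T\times\Bbb Z/n\Bbb Z$ with Haar measure, put
$$
T(z,k):=(\lambda z,k),\quad Q_j(z,k):=(\lambda_{j-k}z,k),\quad R(z,k):=(z,k+1).
$$
This is an action of $\Gamma$, and it is free by independence. The operator $U_T$ has pure point spectrum, and each of its eigenvalues has multiplicity $n$.

{\it Example for} (c). Take a free action of $\Lambda$ on a standard non-atomic probability space $(Y,\nu)$, say the Bernoulli one. After discarding an invariant null set, all stabilizers are trivial. Lemma~2.4, applied to $Y$ with one point added, gives a Borel map $\theta:Y\to\Bbb T$ and a number $\lambda\in\Bbb T$ such that $\lambda$ and all the $\theta(y)$ together form an independent family. Let $\Lambda$ act on $\Bbb T\times Y$ through the second coordinate and put
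$$
T(z,y):=(\lambda z,y),\qquad\phi(z,y):=\theta(y).
$$
We obtain a free action of $\Gamma$. For $p=\sum_ip_it^i\in P$, $k\in\Bbb Z$ and $f\in L^2(Y,\nu)$, the operator $V_p$ multiplies the function $z^kf(y)$ by
$$
\omega(p,k,y):=\lambda^k\prod_i\theta(Q^iy)^{p_i}.
$$
Thus the Fourier expansion in $z$ turns $W$ into the multiplication by $\omega$ in $L^2(P\times\Bbb Z\times Y)$, where $P\times\Bbb Z$ carries the counting measure.

The Borel map $\omega$ is one-to-one. Indeed, by independence, the value $\omega(p,k,y)$ determines $k$ and the function $Y\to\Bbb Z$ which equals $p_i$ at $Q^iy$ for each $i$ and vanishes elsewhere. The support of this function is a finite subset of an infinite $Q$-orbit. Its earliest point along the orbit is $y$, because $p_0\ne0$ and $p_i=0$ for $i<0$. So $y$ is determined, and then so is $p$.

Hence $\omega$ is a Borel isomorphism onto its image. Therefore $W$ is unitarily equivalent to the multiplication by the independent variable in $L^2(\Bbb T,\sigma)$, where $\sigma$ is the $\omega$-image of a probability equivalent to the measure on $P\times\Bbb Z\times Y$. As $\nu$ has no atoms, neither has $\sigma$. So $W$ has simple continuous spectrum. It is spectrally disjoint from $U_T$, because $U_T$ has pure point spectrum.
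\qed
\enddemo

The use of independent sets to get simple spectrum is borrowed from the theory of Gaussian systems \cite{CFS, Chapter~14}. Properties (a) and (b), together with the next lemma, amount to the known solution of the homogeneous spectrum problem (\cite{Ag3}, \cite{Da1}, \cite{Ry2}, \cite{DaS}).

\proclaim{Lemma 3.2} If \rom{(a)} and \rom{(b)} hold then $\Cal M(T)=\{n\}$.
\endproclaim

\demo{Proof} Let $\Pi$ be the joint projection-valued spectral measure on $\Bbb T^n$ of the commuting operators $U_{Q_j}\restriction L^2_0(X,\mu)$. For $j\ne k$, the range of $\Pi(\{z_j=z_k\})$ consists of $Q_jQ_k^{-1}$-invariant functions, so it is trivial by (a). Let $D_j$ be the set of points of $\Bbb T^n$ with pairwise distinct coordinates, among which $z_j$ has the least argument in $[0,2\pi)$. Then $L^2_0(X,\mu)$ is the orthogonal sum of the ranges of the $n$ projections $\Pi(D_j)$. Since $U_R^{-1}U_{Q_j}U_R=U_{Q_{j+1}}$, we have $U_R^{-1}\Pi(D_j)U_R=\Pi(D_{j+1})$. The operator $U_T$ commutes with $\Pi$ and with $U_R$. Hence $U_T\restriction L^2_0(X,\mu)$ is an orthogonal sum of $n$ unitarily equivalent operators. By (b), they have simple spectrum.
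\qed
\enddemo

\demo{Proof of Main Theorem} Fix a pair $(a,\phi)$ satisfying (a)--(c). Choose a sequence $e_0,e_1,\dots$ whose set of values is $E\cup\{n\}$, and let $H$ be the subgroup provided by Algebraic Lemma. Its dual group $\widehat H$ is compact and metrizable. We endow it with the Haar probability. For a.e. $x\in X$, the map $h\mapsto\phi_h(x)$ is a character of $H$, which we denote by $\Phi(x)$. Define a transformation $S$ of $X\times\widehat H$ by
$$
S(x,\kappa):=(Tx,\Phi(x)\kappa).
$$
The space $L^2(X\times\widehat H)$ is the orthogonal sum over $h\in H$ of the subspaces $\{f(x)\kappa(h)\mid f\in L^2(X,\mu)\}$. On the $h$-th subspace, $U_S$ acts as $V_h$. Therefore \thetag{1-1} and \thetag{3-1} give a unitary equivalence
$$
U_S\restriction L^2_0(X\times\widehat H)\ \cong\ \big(U_T\restriction L^2_0(X,\mu)\big)\oplus\bigoplus_{p\in P}V_p^{\oplus e_{\deg p}},\tag3-2
$$
where $V^{\oplus e}$ is the sum of $e$ copies of $V$.

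By (a) and (c), all the summands in \thetag{3-2} have continuous spectrum. Hence $S$ is weakly mixing. By (c), the operators $V_p$, $p\in P$, have simple spectrum and are spectrally disjoint from each other and from $U_T$. Every degree $0,1,2,\dots$ occurs in $P$. Thus \thetag{3-2} and Lemma~3.2 yield
$$
\Cal M(S)=\Cal M(T)\cup\{e_0,e_1,\dots\}=E\cup\{n\}.\qed
$$
\enddemo

\head 4. Concluding remarks
\endhead

A Bernoulli shift realizes $\{\infty\}$. Every other non-empty subset of $\Bbb N\cup\{\infty\}$ contains some $n\in\Bbb N$. Hence Main Theorem answers the question stated in Section~0, which is problem (Pr1) of \cite{Da4}.

\proclaim{Corollary 4.1} Every non-empty subset of $\Bbb N\cup\{\infty\}$ equals $\Cal M(S)$ for some weakly mixing transformation $S$.
\endproclaim

This includes the sets $\{3,4\}$ and $\{3,5\}$, which are named in \cite{Da2, Section~4} as the simplest ones missed by the constructions discussed there.

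The extensions of transformations with homogeneous spectrum in \cite{Da1} realize the sets $n\cdot(E\cup\{1\})$, in which all multiplicities are divisible by $n$. We avoid this restriction because no relation is imposed between $\phi$ and $R$. The symmetry $R$, which produces the multiplicity $n$, is used only in the base. The multiplicities of the other components come from $Q$ alone.

The pair $(a,\phi)$ depends only on $n$. Thus all sets containing $n$ are realized on factors of a single weakly mixing transformation, namely the one corresponding to $H=G$.

Finally, ours is an existence proof. Unlike \cite{Da2}, it does not describe $S$ by explicit cutting and stacking, and unlike \cite{Da3}, it does not provide mixing realizations.

\Refs
\widestnumber\key{G--L}

\ref\key Ag1 \by O. N. Ageev \paper On ergodic transformations with homogeneous spectrum \jour J. Dynam. Control Systems \vol 5 \yr 1999 \pages 149--152 \endref

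\ref\key Ag2 \bysame \paper On the multiplicity function of generic group extensions with continuous spectrum \jour Ergodic Theory Dynam. Systems \vol 21 \yr 2001 \pages 321--338 \endref

\ref\key Ag3 \bysame \paper The homogeneous spectrum problem in ergodic theory \jour Invent. Math. \vol 160 \yr 2005 \pages 417--446 \endref

\ref\key BK \by P. J. Burton and A. S. Kechris \paper Weak containment of measure preserving group actions \paperinfo arXiv:1611.07921 \endref

\ref\key CFS \by I. P. Cornfeld, S. V. Fomin and Ya. G. Sinai \book Ergodic theory \publ Springer \yr 1982 \endref

\ref\key Da1 \by A. I. Danilenko \paper Explicit solution of Rokhlin's problem on homogeneous spectrum and applications \jour Ergodic Theory Dynam. Systems \vol 26 \yr 2006 \pages 1467--1490 \endref

\ref\key Da2 \bysame \paper On new spectral multiplicities for ergodic maps \jour Studia Math. \vol 197 \yr 2010 \pages 57--68 \finalinfo arXiv:0904.4808 \endref

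\ref\key Da3 \bysame \paper New spectral multiplicities for mixing transformations \paperinfo arXiv:0908.1640 \endref

\ref\key Da4 \bysame \paper A survey on spectral multiplicities of ergodic actions \paperinfo arXiv:1104.1961 \endref

\ref\key DaS \by A. I. Danilenko and A. V. Solomko \paper Ergodic Abelian actions with homogeneous spectrum \paperinfo arXiv:1001.2259 \endref

\ref\key G--L \by G. R. Goodson, J. Kwiatkowski, M. Lema\'nczyk and P. Liardet \paper On the multiplicity function of ergodic group extensions of rotations \jour Studia Math. \vol 102 \yr 1992 \pages 157--174 \endref

\ref\key KaL \by A. Katok and M. Lema\'nczyk \paper Some new cases of realization of spectral multiplicity function for ergodic transformations \jour Fund. Math. \vol 206 \yr 2009 \pages 185--215 \endref

\ref\key Ke \by A. S. Kechris \book Global aspects of ergodic group actions \publ Amer. Math. Soc. \yr 2010 \endref

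\ref\key KL \by J. Kwiatkowski, Jr. and M. Lema\'nczyk \paper On the multiplicity function of ergodic group extensions. II \jour Studia Math. \vol 116 \yr 1995 \pages 207--215 \endref

\ref\key Na \by M. G. Nadkarni \book Spectral theory of dynamical systems \publ Birkh\"auser \yr 1998 \endref

\ref\key vN \by J. von Neumann \paper Ein System algebraisch unabh\"angiger Zahlen \jour Math. Ann. \vol 99 \yr 1928 \pages 134--141 \endref

\ref\key OW \by D. S. Ornstein and B. Weiss \paper Ergodic theory of amenable group actions. I: The Rohlin lemma \jour Bull. Amer. Math. Soc. (N.S.) \vol 2 \yr 1980 \pages 161--164 \endref

\ref\key Os \by V. I. Oseledets \paper On the spectrum of ergodic automorphisms \jour Soviet Math. Dokl. \vol 7 \yr 1966 \pages 776--779 \endref

\ref\key Ro \by E. A. Robinson \paper Ergodic measure preserving transformations with arbitrary finite spectral multiplicities \jour Invent. Math. \vol 72 \yr 1983 \pages 299--314 \endref

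\ref\key Ry1 \by V. V. Ryzhikov \paper Transformations having homogeneous spectra \jour J. Dynam. Control Systems \vol 5 \yr 1999 \pages 145--148 \endref

\ref\key Ry2 \bysame \paper Spectral multiplicities and asymptotic operator properties of actions with invariant measure \jour Sb. Math. \vol 200 \yr 2009 \pages 1833--1845 \endref

\endRefs

\enddocument
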